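\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\pionealg}{\pi_1^{\mathrm{alg}}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\pp}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\II}{\mathcal I}
\newcommand{\UU}{\mathcal U}
\newcommand{\EE}{\mathcal E}
\newcommand{\kb}{\bar\Bbbk}
\numberwithin{equation}{section}

\title[The fundamental group of surfaces with $K^2<4\chi$]{On the order of the algebraic fundamental group of surfaces with $K^2<4\chi$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be a minimal complex surface of general type with $q(S)=0$ and $K^2_S<4\chi(S)$. We show that:
\begin{itemize}
\item If $S$ has no irregular \'etale cover, then $|\pionealg(S)|\le16$. The bound drops to $9$ if $K^2_S=4\chi(S)-2$, and to $8$ if $K_S^2\le 4\chi(S)-3$.
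\item These bounds are attained for every value of $4\chi-K^2$, and the order $16$ occurs for every value of $\chi$.
\item If $S$ has an \'etale cover of degree $>16$, then it has an irregular one, coming from a pencil of one of three explicit types.
\end{itemize}
\end{abstract}
\maketitle

\section{Introduction}

For a minimal surface $S$ of general type, set
$$\delta(S):=4\chi(S)-K^2_S.$$
Reid conjectured in \cite[Conjecture 4]{R1} that, when $\delta(S)>0$, the group $\pionealg(S)$ is finite or commensurable with the fundamental group of a curve. Pardini's proof of the Severi inequality \cite{Pa} settles this for surfaces with an irregular \'etale cover. For the other surfaces the conjecture predicts a finite group, but it gives no bound on the order.

Precise results have been obtained in the smaller region $K^2\le 3\chi$ by Mendes Lopes and Pardini, partly with Ciliberto, following work of Horikawa, Reid and Xiao:
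\begin{itemize}
\item[(I)] for $K^2_S<3\chi(S)$, a surface without irregular \'etale covers has $|\pionealg(S)|\le 9$ \cite{MP1}. The orders $8$ and $9$ occur only for numerical Campedelli surfaces \cite{MP1,CMP}, and the order is at most $5$ when $K^2_S\le3\chi(S)-2$ \cite{MP2}.
\item[(II)] for $K^2_S\le3\chi(S)$, the regular surfaces with an irregular \'etale cover are those with a free pencil of hyperelliptic curves of genus $3$ having four or more double fibres \cite{MP1}.
\end{itemize}
The bound $9$ already fails on the line $K^2=3\chi$: the surfaces of Keum and Naie with $p_g=0$ and $K^2=3$ have fundamental group of order $16$ (cf. \cite{Na,MP4}).

\medskip
Our main result is that a single constant bounds the order throughout the range of Reid's conjecture.

\begin{thm}\label{bound}
Let $S$ be a minimal surface of general type with $K^2_S<4\chi(S)$ and without irregular \'etale covers. Then $\pionealg(S)$ is finite and
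$$|\pionealg(S)|\le\begin{cases}16&\text{if } K^2_S=4\chi(S)-1,\\ 9&\text{if } K^2_S=4\chi(S)-2,\\ 8&\text{if } K^2_S\le4\chi(S)-3.\end{cases}$$
\end{thm}

The second bound is attained by numerical Campedelli surfaces \cite{MP3}. The other two are attained as well, so Theorem \ref{bound} gives the exact maximum for each value of $\delta$.

\begin{thm}\label{sharp}
There exist minimal surfaces of general type with:
\begin{enumerate}
\item $K^2=4\chi-1$ and fundamental group of order $16$, for every $\chi\ge1$;
\item $K^2=4\chi-j$ and fundamental group $\Z_2^3$, for every $j\ge2$.
\end{enumerate}
\end{thm}

The same method extends (II) to the whole range, in an effective form.

\begin{thm}\label{irr}
Let $S$ be a minimal surface of general type with $q(S)=0$ and $K^2_S<4\chi(S)$. The following are equivalent:
\begin{itemize}
\item[(a)] $S$ has an irregular \'etale cover;
\item[(b)] $S$ has an \'etale cover of degree $>16$;
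\item[(c)] there is a fibration $f\colon S\to\pp^1$ of one of the types in the table.
\end{itemize}
\begin{center}
\renewcommand{\arraystretch}{1.4}\small
\begin{tabular}{llll}
&general fibre&multiple fibres&lower bound for $K^2_S$\\ \hline
(i)&hyperelliptic, odd genus $g$&$r\ge4$, double&$\frac{4(g-1)}g\chi+\frac{g^2-1}g(r-4)$\\
(ii)&nonhyperelliptic, genus $3$&$r\ge4$, double&$3\chi+3r-10$\\
(iii)&nonhyperelliptic, genus $4$&$r\ge3$, triple&$\frac{24}7\chi+\frac{32}7(r-3)$
\end{tabular}
\end{center}
In each case the bound in the last column holds, and it is attained for the least value of $r$.
\end{thm}

An \'etale $G$-cover $Y\to S$ violating Theorem \ref{bound} has $\delta(Y)\ge17$. In \S2 we show that, if the canonical map of such a surface is birational, then $Y$ lies birationally on a threefold $W$ with $2K_W+Y$ not pseudoeffective. In \S3 we run the $G$-equivariant minimal model program for $(W,\frac12Y)$ and bound $|G|$ for each outcome.

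The plan of studying \'etale covers through the quadrics containing their canonical image is due to Reid, who conjectured the existence of the threefold \cite{R1,R4}. It is carried out near the Castelnuovo line in \cite{MP1,CMP}, and Mella \cite{Me} applied Mori theory to such threefolds. The statement on points that we need is a case of a conjecture of Eisenbud and Harris \cite{EH}. Its proof uses symmetric position, as in \cite{Pk}, and arguments with minimal subspaces borrowed from additive combinatorics \cite{Pt,BSZ}. In the Fano case we rely on the degree bound in the preprint \cite{JZZ} of Jiang, Zhang and Zou. The upper bounds use only finite covers, so we make no claim of finiteness for the topological fundamental group.

\medskip
{\bf Notation and conventions.} Varieties are complex and projective unless otherwise stated, and covers are connected. A surface is called ruled if it is birationally ruled. We write $\sim$ for linear and $\equiv$ for numerical equivalence, and often omit pull-backs. For subspaces $A,B$ of an algebra, $AB$ is the span of the products; $A(-T)$ is the subspace of elements of $A$ vanishing on a set of points $T$.

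\section{The proof of Theorem \ref{bound}: quadrics}

We begin with two consequences of symmetry.

\begin{lem}\label{unif}
Let a group act semilinearly on a direct sum of lines indexed by a finite set $T$, inducing all permutations of the lines.
\begin{enumerate}
\item A nonzero element of a stable subspace $A$ has fewer than $\dim A$ zero coordinates.
\item If $A,B$ are nonzero stable spaces of functions on $T$, then $\dim AB\ge\min\{|T|,\dim A+\dim B-1\}$.
\end{enumerate}
\end{lem}
\begin{proof}
Some set of $\dim A$ coordinates is independent on $A$, hence every such set is. This gives (1). In a set of at most $\dim A+\dim B-1$ points, any one point can therefore be separated from the others by a product $ab$, which gives (2).
\end{proof}

\begin{lem}\label{tangent}
Let $\II$ be a space of quadrics through the coordinate points of $\pp^{N-1}$, with coordinates $e_1,\dots,e_N$. Assume that linear dependence modulo $\II$ among the products $e_ae_b$, $a\ne b$, is invariant under permutations of the indices. If the scheme defined by $\II$ has tangent space of dimension $\ge t$ at a coordinate point, then $\II$ has codimension at least $(t+1)N-\binom{t+1}2$.
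\end{lem}
\begin{proof}
Let $r_j$ be the rank modulo $\II$ of the $e_ae_b$ with $a<b\le j$. The tangent space has dimension $r_N-r_{N-1}$. By symmetry, any $t$ products involving a given index are independent modulo those not involving it. Hence $r_j-r_{j-1}\ge\min\{t,j-1\}$ for all $j$. The codimension of $\II$ is $N+r_N$.
\end{proof}

\begin{prop}\label{points}
Let $\Bbbk$ be a field of characteristic $0$. Let $\Gamma\subset\pp^{k-1}_\Bbbk$ be a nondegenerate finite reduced scheme such that the Galois group of $\kb/\Bbbk$ induces all permutations of its $d$ geometric points. Assume that $\Gamma$ imposes $h\le3k-5$ conditions on quadrics and fewer than $d$ conditions on cubics.

Then no point of $\Gamma$ is isolated in the intersection $Q$ of the quadrics containing $\Gamma$.
\end{prop}

\begin{proof}
Suppose that one point, and hence every point, is isolated. Let $Z$ be the union of the components of the scheme $Q$ supported on $\Gamma$. By Lemma \ref{tangent} with $t=2$, they are curvilinear, of a common length $\ell\ge1$. We will prolong one of them, inside $Q$, to length $\ell+1$.

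\smallskip
\emph{Step 1: the set-up.} We work over $\kb$. Let $\II$ be the space of quadrics through $\Gamma$. Dividing by a $\Bbbk$-rational linear form, regard the space $V$ of linear forms as a subspace of $\OO_Z$ containing $1$. Then $V^2$ has dimension $h$ and injects into $\OO_\Gamma$. By Lemma \ref{unif} and the assumption on cubics, $h\ge 2k-1$ and $d\ge h+k$; in particular $k\ge4$. Also, a quadric through $h$ points of $\Gamma$ belongs to $\II$.

Choose $p_1,\dots,p_k\in\Gamma$, with dual basis $e_1,\dots,e_k$ of $V$. We identify a point with its index, and put
$$V_a:=\langle e_1,\dots,e_a\rangle,\qquad J:=\{3,\dots,k\},\qquad \varepsilon_a:=\dim (V_aV/V_{a-1}V)-1 .$$
So $\varepsilon_a$ is the rank of the products $e_ae_l$, $l>a$, modulo $V_{a-1}V$. By symmetry, and since $e_ae_{a+1}\in V_aV$, the $\varepsilon_a$ decrease strictly until they reach $0$. We have $\varepsilon_1=k-1$ and $\sum\varepsilon_a=h-k$. Hence
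\begin{equation}\label{Delta}
\Delta:=\dim V^2(-J)/V_2V=\sum_{a\ge3}\varepsilon_a\le k-4-\varepsilon_2 .
\end{equation}
Thus $U:=\{(a,b)\in V\oplus V: ae_2=be_1\}$ has dimension $k-1-\varepsilon_2\ge\Delta+3$.

Only the multiples of $(e_1,e_2)$ in $U$ vanish on $J$, because $\Gamma$ does not lie on two hyperplanes. If $(a,b),(a',b')\in U$, then $ab'-a'b$ vanishes on $\Gamma\setminus J$, and so it is zero in $\OO_Z$. By symmetry, for general $(a,b)\in U$ both entries are units at each $m\in J$. The unit $t_m:=b/a\in\OO_{Z,p_m}$ satisfies $b'=t_ma'$ for all $(a',b')\in U$.

Again by symmetry, $e_1$ generates the maximal ideal at $m\in J$. So we can write $\OO_{Z,p_m}=\kb[\xi_m]/(\xi_m^\ell)$ with $e_1=\xi_m$. Let $\OO^+$ be the algebra obtained from $\OO_Z$ by replacing these factors by $\kb[\xi_m]/(\xi_m^{\ell+1})$, for $m\in J$. Lift $e_1$ and $e_2$ to $\OO^+$ as $\xi_m$ and $t_m\xi_m$. Multiplication by $e_1$ or $e_2$ is then a well defined map $\OO_Z\to\OO^+$.

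Once $e_3,\dots,e_k$ are lifted too, a quadric $q\in\II$ takes a value $\sum_{m\in J}\nu_m(q)\xi_m^\ell$ in $\OO^+$. We call $q$ \emph{good at $m$} if $\nu_m(q)=0$. The elements of $\II$ in the ideal $(V_2)$ are good everywhere. It suffices to find liftings for which all of $\II$ is good at $k$.

\smallskip
\emph{Step 2: functionals.} Let $\UU$ be the space of linear functionals $\Phi$ on $\OO^+$ with $\Phi(V_2V^2)=0$. Define $\alpha\colon\UU\to\kb^J$ by $\alpha_m(\Phi):=\Phi(\xi_m^\ell)$. We claim that
\begin{equation}\label{alpha}
\dim\alpha(\UU)\ge\Delta+2 .
\end{equation}
Let $(a,b)\in U$ and let $\lambda$ be a functional on $\OO_Z$ killing $aV^2+bV^2$. The formula $\Phi(e_1y+e_2z):=\lambda(ay+bz)$ is well defined on the ideal $(e_1,e_2)$ of $\OO^+$, as one checks on each factor. Any extension of $\Phi$ to $\OO^+$ lies in $\UU$, and $\alpha_m(\Phi)=a(p_m)\lambda(\xi_m^{\ell-1})$.

If $\ell=1$, there is a $\lambda$ killing $V^3$ and, by symmetry, nonzero on every factor. Letting $(a,b)$ vary in $U$ gives \eqref{alpha}.

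Let $\ell\ge2$. Choose a $\Bbbk$-rational subspace $X\subset V$ containing $1$, minimal subject to $\dim XV\le2\dim X+k-5$. Then $\dim XV/X'V\le 2\dim X/X'$ for every rational subspace $X'\subset X$ containing $1$. Let $1=v_1,\dots,v_k$ be a rational basis of $V$ and put
$$N_i:=V+v_1X+\dots+v_iX,\qquad X_i:=\{x\in X: v_ix\in N_{i-1}\}\quad(i\ge2).$$
Since $1\in X_i$, we get
$$\dim N_iV/N_{i-1}V\le\dim XV/X_iV\le2\dim X/X_i=2\dim N_i/N_{i-1}.$$
Adding up, $\dim XV^2\le h+2(\dim XV-k)$. The image of $XV^2$ in $\OO_\Gamma$ has dimension at least $h+\dim X-1$, by Lemma \ref{unif}. So the kernel has dimension at most $(h-k)+(2\dim X-5)-\dim X+1\le h-4$.

This kernel contains the intersection of $XV^2$ with the socle of $\OO_Z$. By Lemma \ref{unif}, no nonzero element of that intersection is supported on $J$. Hence there are functionals $\lambda$ killing $XV^2$ with arbitrary values $\lambda(\xi_m^{\ell-1})$, $m\in J$. On the other hand $V_2X\subset(XV)(-J)$ has dimension at most $2\dim X-3$, so $\dim U\cap(X\oplus X)\ge3$. By symmetry, a general $(a,b)$ in this space has $a(p_m)\ne0$ for all $m\in J$. Thus $\alpha$ is surjective, and \eqref{alpha} follows from \eqref{Delta}.

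By Galois descent, choose $\UU_2\subset\UU$ of dimension $\Delta+2$, on which $\alpha$ is injective, and stable under the Galois elements that fix $p_1,p_2$ and preserve $J$.

\smallskip
\emph{Step 3: the liftings.} Start with arbitrary liftings. If $\Phi\in\UU$ and $\alpha_a(\Phi)=0$, then $\Phi_a(y):=\Phi(e_ay)$ is a well defined functional on $\OO_Z$ killing $V_2V$. So there is a nonzero $\Phi\in\UU_2$ with $\alpha_3(\Phi)=0$ and $\Phi_3(V^2(-J))=0$. On $V^2$ we have $\Phi_3(y)=\sum_{m\in J}\kappa_my(p_m)$ for some scalars $\kappa_m$.

Take $m\ge4$ with $\alpha_m(\Phi)\neq0$. For $q=e_1x_1+e_2x_2+e_3x_3\in\II$ we find
$$\alpha_m(\Phi)\nu_m(q)=\Phi(e_mq)=\kappa_mx_3(p_m).$$
Adding a multiple of $\xi_m^\ell$ to the lifting of $e_3$ therefore makes all such $q$ good at $m$. The resulting lifting is unique: since $\varepsilon_3\le\Delta<k-3$, some such $q$ has $x_3(p_m)\ne0$.

By symmetry, for all distinct $a,m\in J$ there is a unique lifting of $e_a$ at $m$ for which $\II\cap(e_1,e_2,e_a)$ is good at $m$. We use these liftings, and lift $e_m$ at $m$ as a polynomial of degree $<\ell$ in $\xi_m$. These choices are compatible with the Galois action.

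\smallskip
\emph{Step 4: for every $j$, the quadrics of $\II\cap(V_j)$ are good at all $m>j$.} For $j=k-1$ this is the desired contradiction. Let $j$ be the least index for which it fails; then $j\ge4$.

If $\varepsilon_{j-1}=0$, then $\II\cap(V_j)$ is spanned by its elements in the ideals $(V_{j-2},e_{j-1})$ and $(V_{j-2},e_j)$. These are good at $m>j$ by minimality and symmetry. So $\varepsilon_{j-1}\ge1$ and $\varepsilon_2\ge j-2$. By \eqref{Delta}, the set $I:=\{j+1,\dots,k\}$ has at least $\Delta+2$ elements.

From now on ``stable'' refers to the Galois elements fixing $p_1,\dots,p_j$ and preserving $I$. Put $V':=V(-\{3,\dots,j\})$. For a stable $X$ with $V_2\subset X\subset V'$ set
$$n(X):=\dim V'/X,\qquad \Delta(X):=\dim (XV)(-J)/V_2V .$$
Fix $X$ minimal subject to $n(X)+\Delta(X)\le\Delta$; the space $V'$ satisfies this condition. Then $\dim X/V_2=|I|-n(X)\ge\Delta(X)+2$.

Let $X'\supset V_2$ be a stable subspace of $X$ of codimension $c\le\Delta(X)$. Then $X'\ne V_2$, so $X'$ has no base point on $I$. Using also the minimality of $X$, we obtain
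\begin{equation}\label{minimal}
XV=X'V'+(XV)(-J),\qquad \dim XV/X'V\le c-1\quad\text{if } c>0.
\end{equation}

For $2\le a\le j$ put $M_a:=V_2V+e_3X+\dots+e_aX\subset (XV)(-J)$, and for $a\ge3$ put $c_a:=\dim M_a/M_{a-1}$. We construct stable subspaces $\UU_a\subset\UU_{a-1}$ of codimension at most $c_a$, for $3\le a<j$, such that
\begin{equation}\label{kill}
\Phi\big(e_a\,X\,V(-p_a)\big)=0\qquad\text{for }\Phi\in\UU_a.
\end{equation}
Let $\Phi\in\UU_{a-1}$. The space $X_a:=\{x\in X:e_ax\in M_{a-1}\}$ contains $V_2$ and has codimension $c_a$ in $X$. For $x\in X_a$, the relation $e_ax\in M_{a-1}$ is a quadric of $\II\cap(V_a)$, good at all $m>a$. After multiplication by $e_l$, $l>a$, it therefore holds in $\OO^+$, and the earlier cases of \eqref{kill} give $\Phi(e_axe_l)=0$. For $l<a$ the same vanishing follows directly from \eqref{kill} for $l$, or from $\Phi\in\UU$. So $\Phi(e_aX_aV(-p_a))=0$.

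If $c_a=0$, take $\UU_a:=\UU_{a-1}$. Otherwise impose the condition $\alpha_a(\Phi)=0$. Then $\Phi_a$ is defined, and by \eqref{kill} it kills $M_{a-1}$, which contains $e_aX_a$. So it kills $X_aV$. By \eqref{minimal}, at most $c_a-1$ further conditions make it kill $XV$. This defines $\UU_a$.

Finally, let $\UU'\subset\UU_{j-1}$ be defined by $\alpha_j(\Phi)=0$ and $\Phi_j((XV)(-J))=0$. As $\Phi_j$ automatically kills $M_{j-1}$, the codimension of $\UU'$ in $\UU_2$ is at most $1+\Delta(X)$. Hence $\dim\UU'\ge n(X)+1$. The space $X':=\{x\in X:e_jx\in V_2V\}$ has codimension at most $\Delta(X)$ in $X$, and $\Phi(e_jX'V')=0$ by Step 3. So \eqref{minimal} gives $\Phi(e_jXV)=0$ for $\Phi\in\UU'$.

Any $q\in\II\cap(V_j)$ can be written $\sum_{a\le j}e_ax_a$ with $x_a\in V(-p_a)$. Thus
$$0=\Phi(xq)=\sum_{m\in I}\alpha_m(\Phi)\,x(p_m)\,\nu_m(q)\qquad(\Phi\in\UU',\ x\in X).$$
Since $|I|\ge\Delta+2$, Lemma \ref{unif} shows that $\alpha(\UU')$ injects into $\kb^I$. The image of $X$ in $\kb^I$ has dimension $|I|-n(X)$. By Lemma \ref{unif} the product of these two spaces is $\kb^I$. Hence $\nu_m(q)=0$ for all $m\in I$, against the choice of $j$.
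\end{proof}

\begin{prop}\label{threefold}
Let $Y$ be a minimal surface of general type with $\delta:=\delta(Y)\ge17$ and birational canonical map. Then the canonical image $Y_0$ lies on a unique component $W_0$ of the intersection of the quadrics containing it. This component is a threefold, smooth at the general point of $Y_0$.

Let $W\to W_0$ be any resolution on which the strict transform $Y'$ of $Y_0$ is smooth, and let $H$ be the pull-back of a general hyperplane. Then:
\begin{enumerate}
\item $(2K_W+Y')H^2\le12-\delta<0$;
\item the surface $H$ is ruled;
\item $K_W+Y'-H$ is linearly equivalent to an effective divisor.
\end{enumerate}
\end{prop}
\begin{proof}
Write $p_g=p_g(Y)$ and $k=p_g-2$. The Hilbert function of $Y_0$ satisfies
\begin{equation}\label{P2}
h_{Y_0}(2)\le h^0(2K_Y)=5\chi(Y)-\delta\le5p_g+5-\delta .
\end{equation}
Let $\Gamma\subset\pp^{k-1}$ be the generic codimension $2$ linear section of $Y_0$, over the function field of the Grassmannian. Its Galois group is the full symmetric group \cite{EH}, and
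$$h_\Gamma(2)\le h_{Y_0}(2)-p_g-(p_g-1)\le3k+12-\delta\le3k-5.$$
On a blow-up of $Y$, the set $\Gamma$ is the transverse intersection of two members of the free moving part $M$ of $K$. By the residue theorem it imposes dependent conditions on $|K+2M|$, hence on cubics.

By Proposition \ref{points}, the intersection of the quadrics through $Y_0$ has dimension at least $3$ along $Y_0$. Now apply Lemma \ref{tangent} with $t=4$ to $p_g$ general points of $Y_0$. By \eqref{P2}, the tangent space of this intersection at a general point of $Y_0$ has dimension at most $3$. This proves the assertions on $W_0$.

Let $w=H^3$ and let $C_0\subset\pp^{k-1}$ be a general curve section of $W_0$. Since $h_{W_0}(2)=h_{Y_0}(2)$, Castelnuovo's estimate gives
$$k+\min\{w,2k-3\}\le h_{C_0}(2)\le3k-5,$$
so $w\le2k-5$. By Clifford's theorem the hyperplane series of $C_0$ is nonspecial, and so the geometric genus $\gamma$ of $C_0$ is at most $w-k+1$. Therefore $K_WH^2=2\gamma-2-2w\le-2k$. Since $Y'H^2\le K_Y^2\le4k+12-\delta$, we get (1). Since $(K_W+H)H^2<0$, we get (2).

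By Kawamata--Viehweg vanishing, $H^2(\OO_W)$ injects into $H^2(\OO_H)=0$. Also $H^2(\OO_H(H))=0$. So $H^2(W,H)=0$, that is, $H^1(W,K_W-H)=0$. A nonzero section of $K_{Y'}-H|_{Y'}$ therefore lifts to $K_W+Y'-H$.
\end{proof}

\section{The proof of Theorem \ref{bound}: free actions}

In this section $Y\to S$ is an \'etale $G$-cover of a regular minimal surface of general type. We write $\delta:=\delta(Y)=|G|\,\delta(S)$ and assume that
\begin{equation}\label{standing}
\delta\ge17,\qquad |G|\ge9,\qquad(|G|,\delta)\ne(9,18).
\end{equation}
Our aim is to show that $Y$ has an irrational pencil.

Every smooth $G$-equivariant model of $Y$ maps to $Y$, so $G$ acts freely on it. Equivariant vector bundles on such a model descend to the quotient. Hence \emph{their Chern numbers, intersection numbers and Euler characteristics are divisible by $|G|$}. The first lemma extends an argument of Beauville (\cite[Cor. 5.8]{Be}, cf. \cite[Prop. 4.1]{MP1}).

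\begin{lem}\label{rational}
Let $\varphi\colon Y\dashrightarrow R$ be a dominant equivariant map of degree $e\le3$ to a smooth rational $G$-surface. Then $e=3$, $|G|=9$ and $\delta\ge27$. Moreover, every $G$-invariant nef and big class $c$ on $R$ satisfies $-K_Rc\le3\sqrt{c^2}$.
\end{lem}
\begin{proof}
Resolve $\varphi$ equivariantly. Suppose that a subgroup $G'$ fixes a point $P\in R$, and resolve $\OO_P$ by $G'$-equivariant vector bundles $F_i$. Riemann--Roch gives $\sum(-1)^i\chi(\varphi^*F_i)=e$, so $|G'|$ divides $e$. Each element of $G$ has a fixed point on $R$, by the holomorphic Lefschetz formula. Thus $G$ is an $e$-group, with $e=2$ or $3$. Considering $\varphi^*T_R$, we see that $|G|$ divides $e(c_1^2+c_2)(R)=12e$. By \eqref{standing}, $e=3$, $|G|=9$ and $\delta\ge27$.

Suppose that $-K_Rc>3\sqrt{c^2}$. Choose a rational number $a>0$ with $a^2c^2>9$ and $(K_R+ac)c<0$, and run the equivariant minimal model program for $K_R+ac$. If it ends with a del Pezzo surface $R_0$ on which $-(K_{R_0}+ac_0)$ is ample, $c_0$ being the image of $c$, then $K_{R_0}^2>a^2c_0^2\ge a^2c^2>9$. So it ends with a conic bundle over $\pp^1$. Having odd order, $G$ fixes a point of $\pp^1$ and a point of the fibre over it. This contradicts the first part of the proof.
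\end{proof}

\begin{lem}\label{pencil}
No equivariant model of $Y$ has an equivariant fibration over $\pp^1$ with fibres of genus $g=2,3,4$ or $6$.
\end{lem}
\begin{proof}
The stabilizer of a point of $\pp^1$ acts freely on the fibre, so its order divides $g-1$, which is $1$ or a prime $\le5$. Hence either $G$ acts trivially on $\pp^1$, or it is a subgroup of $\mathrm{PGL}_2$ of exponent $g-1$. In both cases $|G|\le5$.
\end{proof}

The next lemma will also be used in \S5. For a rank $2$ bundle $E$ on a smooth surface $R$, with $c:=c_1(E)$ and $c_2:=c_2(E)$, the tautological class $H$ of $\pp(E)$ satisfies $H^3=c^2-c_2$ and $K_{\pp(E)}=-2H+K_R+c$.

\begin{lem}\label{bog}
Assume that $c^2>4c_2$ and that $|3H-D|$ contains a prime divisor, where $D$ is a divisor on $R$. Then there is a divisor $M$ on $R$, congruent to $c$ modulo $2$, with $M^2\ge c^2-4c_2$ and $0\le3MN\le(3c-2D)N$ for every nef $N$.
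\end{lem}
\begin{proof}
Bogomolov's theorem gives a saturated line subbundle $A\subset E$ such that $M:=2A-c$ lies in the positive cone and $M^2\ge c^2-4c_2$. It defines a prime divisor in $|H-A|$. Hence $0\le(3H-D)(H-A)N=\frac12(3c-2D-3M)N$.
\end{proof}

Suppose now that the canonical map of $Y$ is birational. The group $G$ acts on the threefold $W_0$ of Proposition \ref{threefold}, and we take $W$ equivariant. The pair $(W,\frac12Y')$ is terminal and $K_W+\frac12Y'$ is not pseudoeffective. Its equivariant minimal model program (cf. \cite{Pr}) does not contract $Y'$, which is not uniruled. So it ends with a $G$-Mori fibre space $X\to B$ such that $(X,\frac12Y_X)$ is terminal and $-(2K_X+Y_X)$ is relatively ample, where $Y_X$ is the transform of $Y'$.

Replacing $W$ by a higher model, we assume that $W\to X$ is a morphism. By Proposition \ref{threefold}(3), $K_X+Y_X$ is big. There are three cases.
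\begin{itemize}
\item[(A)] $B$ is a surface. The general fibre $l$ is a smooth rational curve with $2<Y_Xl<4$. So $Y\dashrightarrow B$ has degree $3$. The surface $B$ is ruled, being dominated by $H$.
\item[(B)] $B$ is a curve. The general fibre is a smooth del Pezzo surface, on which $Y_X$ cuts a smooth curve of class $-tK$ with $1<t<2$. So the fibre is $\pp^2$ or $\pp^1\times\pp^1$, and the curve is a plane quartic, a plane quintic, or of type $(3,3)$.
\item[(C)] $B$ is a point. Then $X$ is a terminal Fano threefold and $Y_X\equiv-tK_X$ with $1<t<2$.
\end{itemize}

\begin{lem}\label{nine}
The canonical map of $Y$ is not of degree $2$ or $3$ onto a rational surface. If it is birational and case {\rm(A)} holds, then $B$ is not rational.
\end{lem}
\begin{proof}
Otherwise Lemma \ref{rational} applies to a smooth equivariant model $R$ of the rational surface in question. So the degree is $3$ and $\delta\ge27$.

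In the first situation let $c$ be the hyperplane class of the canonical image, and put $s^2=c^2$ and $v=-K_Rc\le3s$. We have $3s^2\le K_Y^2\le 4p_g(Y)-13$. By Clifford's theorem and Riemann--Roch on a hyperplane section, $p_g(Y)-1\le(s^2+v)/2$. Hence $\delta\le8+6s-s^2\le17$, a contradiction.

In case (A) we have $0<Hl\le(K_W+Y')l=1$, so the fibres $l$ map to lines of $W_0$. We may assume that the resulting map from $R$ to the Grassmannian is a morphism. It gives a globally generated equivariant rank $2$ bundle $E$ with $\pp(E)\to W_0$ birational. By Proposition \ref{threefold}(3), the transform of $Y$ lies in $|3H-D|$ with $D=K_R+c-Z$ and $Z$ effective.

Put $s^2=c^2$, $v=-K_Rc\le3s$ and $z=Zc\ge0$. Computed on $\pp(E)$, Proposition \ref{threefold}(1) reads $c_2-v+z\le12-\delta\le-15$. Thus
$$0\le c_2\le3s-15,\qquad z\le 3s-15-c_2,\qquad s^2-4c_2\ge s^2-12s+60>0.$$
The index theorem and Lemma \ref{bog}, with $N=c$, give
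$$3s\sqrt{s^2-4c_2}\le 3Mc\le s^2+2v+2z\le s^2+12s-30-2c_2 .$$
The first term minus the last is a concave function of $c_2$. At $c_2=0$ it equals $2s^2-12s+30>0$. At $c_2=3s-15$ it is positive, because $9(s^2-12s+60)-(s+6)^2=8(s^2-15s+63)>0$. This is a contradiction.
\end{proof}

For case (C) we use the following facts on a terminal Fano threefold $X$.
\begin{itemize}
\item[(F1)] $(-K_X)^3\le72$ \cite[Theorem 1.1]{JZZ}.
\item[(F2)] A $\Q$-Cartier Weil divisor is locally linearly equivalent to a multiple of $K_X$ \cite[Cor. 5.2]{Ka1}. Over a point of index $r>1$ there is a divisor of discrepancy $1/r$ \cite{Ka2}.
\item[(F3)] Each non-Gorenstein point has a basket of points $\frac1r(1,-1,b)$, and its index is the least common multiple of their indices. The basket is a single $\frac12(1,1,1)$ only for that quotient singularity. Put $\sigma:=\sum(r-\frac1r)$, summed over all baskets. Then $-K_Xc_2=24-\sigma$, and for a $\Q$-Cartier Weil divisor $D$
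$$\chi(D)=1+\tfrac1{12}D(D-K_X)(2D-K_X)+\tfrac1{12}Dc_2+\textstyle\sum c_P(D).$$
Here $c_P(D)=0$ where $D$ is Cartier, and $12c_P(D)=r-\frac1r-\frac{6b(r-b)}r$ where $D\sim-K_X$ locally \cite[\S\S6, 10]{R3}. Finally, $\sigma\le24$ \cite{KMMT}.
\end{itemize}

\begin{lem}\label{fano}
Case {\rm(C)} does not occur.
\end{lem}
\begin{proof}
Put $A:=-(2K_X+Y_X)$ and $L:=K_X+Y_X$. Both are ample and $G$-linearized, and $L\equiv xA$ for some rational $x>0$. So $-K_X\equiv(x+1)A$ and $Y_X\equiv(2x+1)A$.

Since $(X,\frac12Y_X)$ is terminal, $Y_X$ has isolated singularities. At a point of $Y_X$ of index $r>1$, the multiplicity of $Y_X$ along a divisor of discrepancy $1/r$ is positive and less than $2/r$, so it equals $1/r$. By (F2), $Y_X\sim-K_X$ near that point. Thus $L$ is Cartier along $Y_X$, while $L\sim K_X$ locally off $Y_X$.

\smallskip
\emph{Step 1: the value of $x$.} On $W$, the divisor $2K_W+Y'+A$ is effective, and $L-H$ is $\Q$-effective by Proposition \ref{threefold}(3). With (F1) we get
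$$\delta-12\le AH^2\le AL^2\le\frac{72x^2}{(x+1)^3}\le\frac{32}3 .$$
So $\delta\le22$. By \eqref{standing}, either $|G|=\delta$, or $|G|=\delta/2$ with $\delta=20$ or $22$. In the second case $\chi(S)\ge2$, since a numerical Campedelli surface has $|\pionealg|\le9$ (\cite{R2}, cf. \cite{MP1}). In both cases $\chi(Y)\ge\delta$, so $K^2_Y\ge3\delta$.

On an equivariant resolution of $Y_X$, the pull-back of $A$ differs from a linearized line bundle by exceptional curves, on which $L$ is trivial. Hence $ALY_X$ and $L^2Y_X$ are multiples of $|G|$. Moreover
$$2\delta-24\le2AL^2<ALY_X\le\frac{72x(2x+1)}{(x+1)^3}<28 .$$
It follows that $ALY_X=\delta$. So $x\delta=L^2Y_X\ge K_Y^2\ge 3\delta$, by adjunction. Also $x\in\Z$ if $|G|=\delta$, and $2x\in\Z$ otherwise. Now (F1) applied to
$$(-K_X)^3=\frac{\delta(x+1)^3}{x(2x+1)}$$
leaves only $x\in\{3,4,5\}$, or $x=\frac72$ with $\delta\ge20$.

In all these cases $(-K_X)^3>36$. A nontrivial torsion Weil divisor would give a terminal Fano cover violating (F1). So numerically equivalent $\Q$-Cartier Weil divisors on $X$ are linearly equivalent.

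\smallskip
\emph{Step 2: $A$ is Cartier along $Y_X$.} Vanishing and $K_X+L=-A$ give $\chi(-L)=0$. Let $\sigma_Y$ be the part of $\sigma$ coming from points of $Y_X$. We substitute $D=-L$ and $A^3=\delta/(x(2x+1))$ in (F3) and multiply by $12(x+1)$:
\begin{equation}\label{RR}
x\sigma_Y+\sum_{\text{off }Y_X}\Big[(2x+1)\Big(r-\frac1r\Big)-6(x+1)\frac{b(r-b)}r\Big]=(x-1)\Big(12-\frac{\delta(x+1)}{2x+1}\Big).
\end{equation}
The bracket equals $-\frac32$ for $r=2$. It is nonnegative for $r\ge3$, since then $4b(r-b)\le r^2-1$.

Let $x=\frac72$. Then $2L\sim7A$, so a non-Gorenstein point on $Y_X$ has index $7$ and forces $x\sigma_Y\ge24$. The right side of \eqref{RR} is less than $2$. There would then be at least $15$ basket points of index $2$ off $Y_X$, and $\sigma>24$. So $X$ is Gorenstein along $Y_X$.

Let $x\in\{3,4,5\}$. Then $Y_X\sim(2x+1)A$ and $-K_X\sim(x+1)A$, so all indices off $Y_X$ are odd. As $\delta\ge17$, equation \eqref{RR} gives $\sigma_Y<\frac83$. Hence there is at most one non-Gorenstein point on $Y_X$, and it is of type $\frac12(1,1,1)$. If it exists, $Y_X$ has multiplicity $\frac12$ along its blow-up, so it is an ordinary double point of $Y_X$. Then $G$ preserves the smooth rational curve that resolves it, which is impossible for a free action. So again $X$ is Gorenstein along $Y_X$.

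By (F2), $A$ is Cartier along $Y_X$. Therefore $A^2Y_X=\delta/x$ is a positive multiple of $|G|$. This is impossible, since $x\ge3$ and $|G|\ge\delta/2$.
\end{proof}

\begin{prop}\label{key}
Under assumption \eqref{standing}, $Y$ has an equivariant fibration over a curve of positive genus, whose general fibre has gonality at most $3$ or is a smooth plane quintic.
\end{prop}
\begin{proof}
Write $p_g=p_g(Y)$, so that $K_Y^2\le4p_g-13$.

Suppose that $|K_Y|$ is composed with a pencil of curves $F$. Then $K_Y^2\ge(p_g-1)K_YF\ge(p_g-1)^2F^2$. This forces $F^2=0$ and $g(F)=2$, and the base is irrational by Lemma \ref{pencil}.

Suppose that the canonical map has degree $e\ge2$ onto a surface $\Sigma$. Since $\deg\Sigma\ge p_g-2$, we have $e\le3$. Since $\deg\Sigma<2p_g-4$, the surface $\Sigma$ is ruled \cite[Lemme 1.4]{Be}. It is not rational, by Lemma \ref{nine}, so its ruling induces the required fibration.

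Suppose that the canonical map is birational. In case (A) we use the ruling of $B$, which is irrational by Lemma \ref{nine}. In case (B) the curve $B$ is irrational by Lemma \ref{pencil}. Case (C) is excluded by Lemma \ref{fano}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bound}]
A finite quotient $G$ of $\pionealg(S)$ of order larger than the stated bound gives a cover $Y$ satisfying \eqref{standing}. By Proposition \ref{key}, $Y$ is irregular, contrary to the assumption. So all finite quotients of the profinite group $\pionealg(S)$ satisfy the bound, and hence so does the group.
\end{proof}

\section{The proof of Theorem \ref{sharp}}

We use the following consequence of \cite[Prop. 3.27]{No}: a double cover of a smooth simply connected surface, branched on a smooth nef and big curve, is simply connected. The first construction is that of Keum and Naie (\cite{Na}, cf. \cite{MP4}) with a larger branch curve.

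\begin{proof}[Proof of Theorem \ref{sharp}(1)]
Let $\Lambda=\Lambda_1\oplus\Lambda_2\subset\C^2$ be a product of lattices and let $\omega_i\in\Lambda_i$ be primitive. Let $\Pi$ be generated by $\Lambda$ and
$$\gamma_1(z_1,z_2)=(z_1+\omega_1/2,-z_2),\qquad\gamma_2(z_1,z_2)=(-z_1,z_2+\omega_2/2).$$
Then $\C^2/\Pi$ is an Enriques surface with $8$ nodes. On its resolution, the nodal curves $C_1,\dots,C_8$ have sum divisible by $2$; let $C_8$ correspond to the fixed point of $\iota:=\gamma_1\gamma_2$. The two projections give elliptic pencils $|2F_1|$, $|2F_2|$ with $F_1F_2=1$. Each has two fibres of type $I_0^*$, whose simple components are the $C_i$.

Put $D:=2F_1+2\chi F_2-C_8$, so that $D^2=8\chi-2$. Since $2F_1-C_8$ is effective, one checks on the components of these fibres that $D$ is nef and has degree $0$ only on $C_1,\dots,C_7$. Also $DF\ge2$ for every half-fibre $F$ of an elliptic pencil. So $|D|$ is free \cite[Theorem 4.4.1]{CD}, and we take $D$ smooth.

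Let $\Sigma$ be obtained by contracting $C_1,\dots,C_7$. As $D+C_1+\dots+C_7$ is even, there is a smooth double cover $S\to\Sigma$ branched on $D$ and on the seven nodes. Its canonical class is numerically the pull-back of $D/2$, hence ample. The double cover formulae give $K_S^2=4\chi-1$ and $\chi(S)=\chi$.

The fundamental group of the smooth locus of $\Sigma$ is the quotient of $\Pi$ by the normal closure of $\iota$. This closure is generated by $\iota$, $2\Lambda$ and $(\omega_1,\omega_2)$. It has index $16$, and it contains no point reflections other than the conjugates of $\iota$. So the corresponding cover $T\to\Sigma$ is smooth and simply connected. The normalization of $S\times_\Sigma T$ is \'etale of degree $16$ over $S$. It is simply connected, being a double cover of $T$ branched on a smooth ample curve.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}(2)]
Let $R_0\subset\pp^4$ be a smooth intersection of two diagonal quadrics. Let $G=\Z_2^3$ act by an even number of sign changes on $x_1,\dots,x_4$. The element $\kappa$ that changes all four signs has as fixed locus the elliptic curve $C_0=\{x_5=0\}$. The other six involutions have finitely many fixed points, none on $C_0$.

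The quotient $R_0/\kappa$ is a smooth quadric, and $G/\kappa$ preserves its rulings and acts faithfully on each. One ruling gives an equivariant map $\rho\colon R_0\to\pp^1$ of degree $2$ on $C_0$. Put $P:=\OO(1)\otimes\rho^*T_{\pp^1}^{\otimes(2j-3)}$. Every involution acts by $-1$ on the fibres of $P$ over its fixed points, and the invariant sections of $2P$ have no common zero.

Let $R$ be the blow-up of $R_0$ at $j$ orbits contained in $C_0$, and let $C\sim -K_R$ be the strict transform of $C_0$. Then $C^2=4-4j$ and $PC=8j-8$. So $L:=2C+P$ is nef and big, with $LC=0$. The bundle $2L|_C$ descends to the elliptic curve $C/G$, and we choose the orbits so that the descended bundle is trivial. Since $H^1(2L-C)=H^1(K_R+2L)=0$, the invariant part of $|2L|$ is free.

A general invariant member gives a smooth simply connected double cover $Y\to R$. The branch curve misses the fixed loci, over which the involutions act on $L$ by $-1$. So $G$ acts freely on $Y$. The class $K_Y$ is the pull-back of $C+P$, which is nef and big. Finally $\delta(Y)=8-2K_R^2-2K_RL=8j$, so $S:=Y/G$ is as required.
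\end{proof}

\section{The proof of Theorem \ref{irr}}

For a relatively minimal fibration $a\colon Y\to B$ of genus $g$, write $K_a:=K_{Y/B}$, $\EE:=a_*\omega_{Y/B}$ and $\chi_a:=\deg\EE$. One always has $K_a^2\ge\frac{4(g-1)}g\chi_a$ \cite{X}. For nonhyperelliptic fibres of genus $4$ one has $K_a^2\ge\frac{24}7\chi_a$ \cite{Ch,Ko1}, and for plane quintics $K_a^2\ge4\chi_a$ \cite{BS}. The next lemma is in \cite{Ko2} for $g\ge9$ and in \cite{St} for semistable fibrations. We need it for $g=7$ without that assumption.

\begin{lem}\label{trigonal}
If the general fibre of $a$ is trigonal of genus $g\ge7$, then $K_a^2\ge4\chi_a$.
\end{lem}
\begin{proof}
The divisors of the $g^1_3$'s span lines in $\pp(\EE)$. These are parametrized by a smooth surface $\rho\colon R\to B$ with general fibre $F\cong\pp^1$, and we may assume that they define a rank $2$ quotient bundle $E$ of $\rho^*\EE$. It is nef, as $\EE$ is. Put $K:=K_{R/B}$, $c:=c_1(E)$, $u:=c^2$, $v:=-Kc$ and $n:=cF=g-2$.

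The image of $Y$ in $\pp(E)$ has class $3H-(K+c-Z)$ for some divisor $Z$ on $R$, and its relative dualizing sheaf is $H+Z$. On a resolution, $K_a-H$ is effective. Adjunction therefore gives $ZF=0$ and $z:=Zc\ge0$. We also have $K_a^2\ge H^2(3H-K-c+Z)=2u-3c_2+v+z$. Since $\EE\to\rho_*E$ is generically bijective and $R^1\rho_*E=0$, Riemann--Roch gives $2\chi_a\le u-2c_2+v$. Hence
$$K_a^2-4\chi_a\ge c_2-v+z.$$

Contract $R$ to a $\pp^1$-bundle. The multiplicities $m_i$ of $c$ at the centres satisfy $0\le m_i\le n$, and $u-nv=\sum m_i(n-m_i)\ge0$.

Suppose that $c_2+z<v$. Then $4c_2<u$, so Lemma \ref{bog} gives a divisor $M$ with $3Mc\le u+2v+2z$ and $0\le3MF\le n+4$. Put $t:=MF/n\le1$. Since $(M-tc)F=0$, we have $(M-tc)^2\le0$. Thus
$$u-4v+4z<u-4c_2\le M^2\le\tfrac{2t}3(u+2v+2z)-t^2u .$$
Using $z\ge0$ and $v\le u/n$, we obtain
$$1-\tfrac4n<\tfrac{2t}3\big(1+\tfrac2n\big)-t^2\le\tfrac19\big(1+\tfrac2n\big)^2 .$$
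This is false for $n\ge6$. For $n=5$ the number $MF$ is odd, so $t=\frac15$ or $\frac35$, and the first inequality is false.
\end{proof}

\begin{proof}[Proof of Theorem \ref{irr}]
Clearly (a) implies (b).

Assume (b). Proposition \ref{key}, applied to the Galois closure, gives an \'etale $G$-cover $Y$ with an equivariant fibration $a\colon Y\to B$, where $g(B)\ge1$. Dividing by the kernel of the action on $B$, we may assume that $G$ acts faithfully on $B$. The fibres still have gonality at most $3$ or are plane quintics, since a nontrivial free quotient of a curve of genus $6$ has genus $2$.

The induced fibration $f\colon S\to B/G=\pp^1$ has the same general fibre as $a$, say of genus $g$. As $Y\to S$ is \'etale, the ramification index of $B\to\pp^1$ over a point divides the multiplicity of the fibre of $f$ there. By the Hurwitz formula, the multiplicities $m_i$ of $f$ satisfy
\begin{equation}\label{orb}
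\textstyle\sum(1-1/m_i)\ge2 .
\end{equation}
We have $K_a^2-4\chi_a=-\delta(Y)-4(g-1)(g(B)-1)<0$. So the fibres are neither plane quintics nor trigonal of genus $\ge7$.

By adjunction each $m_i$ divides $g-1$. Suppose that the general fibre is hyperelliptic, or trigonal with $g\ge5$. Then its $g^1_2$ or $g^1_3$ is unique, and by Tsen's theorem it is cut by a divisor of $S$. So $m_i=2$ or $m_i=3$, respectively. This excludes trigonal fibres of genus $5$ and $6$. Together with \eqref{orb}, it leaves exactly the types (i), (ii), (iii).

Assume (c), and let $m$ be the common multiplicity of the $r$ multiple fibres. Take a Galois cover $B\to\pp^1$, of degree $N$, branched with index $m$ exactly under these fibres. The normalized base change $a\colon Y\to B$ is \'etale over $S$, and $2g(B)-2=N\eta$ with $\eta:=r(1-\frac1m)-2\ge0$. This proves (a). Moreover
$$K_a^2=N\big(K_S^2-4(g-1)\eta\big),\qquad\chi_a=N\big(\chi(S)-\tfrac12(g-1)\eta\big).$$
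The bounds for (i) and (iii) now follow from the slope inequalities recalled above.

In case (ii), $K_a^2-3\chi_a$ is the length of the cokernel of $\mathrm{Sym}^2\EE\to a_*\omega_{Y/B}^2$. Over each of the $Nr/2$ ramification points, an involution acts freely on the fibre $F$. Its trace is therefore $0$ on $H^0(\omega_F^2)$ and $\pm1$ on $H^0(\omega_F)$, hence $2$ on $\mathrm{Sym}^2H^0(\omega_F)$. So the length is at least $Nr/2$, which gives $K_S^2\ge3\chi(S)+3r-10$.

\smallskip
It remains to give examples with equality. Let $m=2$ or $3$, and let $\Z_m$ act on an elliptic curve $B$ with quotient $\pp^1$. Let $P$ be the pull-back to $B$ of $\OO(1)$, and let $n\ge1$. In each example $q(Y)=1$ and $\Z_m$ acts freely on $Y$, compatibly with $Y\to B$. So $S=Y/\Z_m$ is regular, and $S\to B/\Z_m$ has four double fibres or three triple fibres.

Let $\Z_m$ act diagonally on $\pp^1\times B$, faithfully on both factors. Let $s\ge2$, with $s\ge4$ even if $m=2$. Then $L:=\OO(s)\boxtimes nP$ can be linearized so that the action on its fibre over every fixed point is nontrivial. Let $Y$ be the cyclic $m$-fold cover given by a general invariant section of $mL$. For $m=2$ we get $g=s-1$, $K_S^2=4(g-1)n$ and $\chi(S)=gn$. For $m=3$ we get $g=3s-2$, $K_S^2=24(s-1)n$ and $\chi(S)=(5s-3)n$. This settles (i) and, taking $s=2$, also (iii).

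For (ii), let $\Z_2$ act on $\pp^2\times B$, changing the sign of one coordinate of $\pp^2$. In the total space of $\OO(2)\boxtimes nP$, with fibre coordinate $y$, define $Y$ by
$$y^2=f_4,\qquad f_2=\tau y.$$
Here $f_4$ and $f_2$ are general invariant sections of $\OO(4)\boxtimes2nP$ and $\OO(2)\boxtimes(n+2)P$, and $\tau$ is the anti-invariant section of $2P$. The surface $Y$ is smooth by Bertini's theorem, and the lifting $y\mapsto-y$ of the involution acts freely on it. The general fibre over $B$ is a plane quartic, and $K_Y=\OO(1)\boxtimes(2n+2)P$. Hence $\chi(S)=6n+6$ and $K_S^2=18n+20=3\chi(S)+2$.
\end{proof}

{\em Remark.} Theorem \ref{irr} does not extend to the line $K^2=4\chi$. The example above with $m=s=3$ lies on this line, and its pencil is trigonal of genus $7$. There $\pi_1(Y)=\Z^2$, because the branch curve is smooth and ample. So every \'etale cover of $Y$ has a single irrational pencil, and $S$ has no fibration as in (c).

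\end{document}
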